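# Euler Dynamics for the Lieb–Liniger Gas at Fixed Coupling in the Thermodynamic Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider one-dimensional bosons with a repulsive delta interaction, on a circle of length $L$ and in a slowly varying, time-dependent potential. The coupling constant and the density stay fixed as $L\to\infty$. For initial states in local equilibrium at zero temperature, we prove that on times of order $L$ the density and the momentum converge to the solution of the compressible Euler equations with the exact Lieb–Liniger pressure. The convergence holds as long as this solution is $C^1$ and free of vacuum. No ergodic hypothesis is made and no noise is added. The proof is a Grönwall estimate for the energy of the fluctuations per unit length. It relies on a second result, valid for all times and all data of finite energy density: every limit point of the dynamics is a measure-valued solution of generalised hydrodynamics.

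*Keywords: Lieb–Liniger Gas, Hydrodynamic Limit, Euler Equations, Generalised Hydrodynamics.*

*MSC 2020: 35Q31; 35Q40; 81V73; 82B23; 82C10.*

## 1. Introduction

On large scales, a fluid should obey conservation laws whose fluxes are fixed by the thermodynamics of its constituents. To deduce this from the Schrödinger equation, one must show that the microscopic currents relax to functions of the conserved densities. For interacting quantum particles at fixed density, this relaxation is usually assumed.

The Lieb–Liniger gas [22] is a natural testing ground. It models atoms in a narrow waveguide, and its ground-state energy is known at every coupling. Euler equations with the corresponding pressure have long been used to describe its motion in a trap [25]. Since the model has infinitely many conserved charges, it is not obvious that two equations suffice. Generalised hydrodynamics predicts that they do at zero temperature, until the first shock [13].

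*Our contribution.* We prove this prediction for every repulsive coupling, in the presence of an external force. We also prove that the currents always take the form postulated by generalised hydrodynamics, whatever the initial state of finite energy density.

### 1.1. The Model

We consider $N$ bosons of mass $\frac12$ on $\mathbb T_L=\mathbb R/L\mathbb Z$, with

$$H=-\sum_{i=1}^N\partial_i^2+2c\sum_{i<j}\delta(x_i-x_j),\qquad c>0 .$$

Let $\mathbb T=\mathbb T_1$ and $V\in C^2([0,T]\times\mathbb T;\mathbb R)$. The state evolves according to

$$i\partial_t\Psi=(H+\mathcal V)\Psi,\qquad \mathcal V=\sum_{i}V(t/L,x_i/L).\tag{1.1}$$

The macroscopic variables are $\tau=t/L$ and $\xi=x/L$. Let $e_0(n)$ be the ground-state energy per unit length at density $n$, and set $\mu=e_0'$, $P=n\mu-e_0$. The effective equations for the density $n$ and the velocity $2u$ are

$$\partial_\tau n+2\partial_\xi(nu)=0,\qquad \partial_\tau u+\partial_\xi\big(u^2+\mu(n)+V\big)=0 .\tag{1.2}$$

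We take $N$ of order $L$, so the interaction is never a perturbation. Moreover, $H+\mathcal V$ is not solvable by Bethe ansatz.

### 1.2. Background and Related Works

**Euler limits.** Olla, Varadhan and Yau [27] derived the Euler equations for classical particles with a conservative noise. Nachtergaele and Yau [26] treated fermions under an ergodic hypothesis and a high-momentum cut-off assumption.

**Weak coupling.** When $c\sim1/N$, the gas follows the cubic Schrödinger equation [1]. Ferretti and Koskinen [17] derived the Hartree equation in three dimensions, with the thermodynamic limit taken before the limit of high density and weak coupling. Their restriction to short times was removed in [16]. At general coupling, the static local density approximation with the energy $e_0$ is proved in [23].

**Generalised hydrodynamics.** This theory was proposed in [9, 5], extended to external forces in [15], and tested experimentally in [29]. Its formula for the currents has been derived in the physics literature for Bethe eigenstates and generalised Gibbs states [7, 32]. A formal derivation for the Lieb–Liniger gas from wave packets is given in [14]. Rigorous results exist for classical systems, such as hard rods [6], the box-ball system [10] and the Toda lattice [2]. To our knowledge, no hydrodynamic limit has been proved for the Lieb–Liniger gas at fixed $0<c<\infty$.

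### 1.3. Outline of the Strategy

We adapt the scheme of [17], which builds on [4]. There, the number of fluctuations is propagated together with their energy. Each term in the time derivative is bounded linearly by this functional, with coefficients given by sup norms of the effective solution. The estimate is therefore extensive and survives the thermodynamic limit. The initial state is tested only through its energy and number of fluctuations per unit volume. Related functionals underlie the relative entropy method [11, 31] and weak–strong uniqueness for measure-valued solutions [8].

In our problem there is no condensate. The reference state at each macroscopic point is a moving Fermi sea of rapidities, and the fluctuations are particles outside the sea and holes inside it. We propagate their energy in the frame of the fluid, which also controls their number. The time derivative of this energy contains the deviation of the momentum current from the pressure. The variational principle only bounds this deviation by the square root of the energy, which is not enough.

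We obtain a linear bound in two steps. First, we identify the currents by differentiating a bilocal observable, whose boundary term at two-body collisions is exactly the interaction part of the current. Bilocal charges and their link with current bilinears are known in physics [3, 28], as is the factorisation of such bilinears in stationary states [33]. Second, we expand the resulting momentum current around the Fermi sea.

Section 2 states the results. Section 3 computes the time derivatives of local observables, and Section 4 treats the Fermi seas. Section 5 identifies the currents, and Section 6 closes the Grönwall estimate.

## 2. Setting and Statement of Results

### 2.1. Second Quantisation and Local Charges

For an interval $I$, let $W_m(I)=\{x\in I^m: x_1<\dots<x_m\}$. We identify ordered configurations with finite sets $X$. The Fock space is $\mathcal F(I)=\bigoplus_mL^2(W_m(I))$, and it factorises over disjoint intervals. We set $(\psi_x\Psi)(X)=\Psi(X\cup\{x\})$ and write $\mathcal N_I$ for the number of particles in $I$. The densities of particles, momentum and energy are the forms

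$$\mathsf n(x)=\psi_x^*\psi_x,\qquad \mathsf p(x)=\operatorname{Re}\psi_x^*(-i\partial\psi_x),\qquad \mathsf e(x)=\partial\psi_x^*\partial\psi_x+c(\psi_x^*)^2\psi_x^2 .$$

For any density $\mathsf a$, we write $\mathsf a[g]=\int g\,\mathsf a$. Thus $H=\mathsf e[1]$ has the form

$$\mathfrak h(\Phi,\Psi)=\int_W\nabla\bar\Phi\cdot\nabla\Psi+c\sum_l\int_{\Sigma_l}\bar\Phi\Psi$$

on the domain $\mathfrak Q$ of periodic bosonic $H^1$ functions. Here $W=W_N((-\frac L2,\frac L2))$, and the face $\Sigma_l=\{x_l=x_{l+1}\}$ carries the measure $\prod_{i\ne l}dx_i$.

Let $s_l$ exchange $x_l$ and $x_{l+1}$, and let $D_l=c+\partial_l-\partial_{l+1}$. We use two published results.

**(B1)** [22, 30, 12] The $m$-particle Hamiltonian on $\mathbb T_\ell$ has an orthogonal eigenbasis given on ordered configurations by

$$\chi_\lambda(x)=\sum_{\sigma\in\mathfrak S_m}\operatorname{sgn}(\sigma)\prod_{i<j}(\lambda_{\sigma(j)}-\lambda_{\sigma(i)}-ic)\;e^{i\sum_k\lambda_{\sigma(k)}x_k}.$$

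The rapidities are real and satisfy $\ell\lambda_i+\sum_j2\arctan\frac{\lambda_i-\lambda_j}{c}=2\pi I_i$, with distinct $I_i\in\mathbb Z+\frac{m+1}2$. The energy is $\sum\lambda_i^2$ and the momentum is $\sum\lambda_i$. Each $D_l\chi_\lambda$ is odd under $s_l$.

**(B2)** [18, 20] Let $\mathfrak B_m$ be the space of $\chi\in L^2(\mathbb R^m)$ such that each distribution $D_l\chi$ is odd under $s_l$. Then $\chi\mapsto\sqrt{m!}\,\chi|_{W_m(\mathbb R)}$ is unitary from $\mathfrak B_m$ onto $L^2(W_m(\mathbb R))$.

Statement (B2) is the Plancherel theorem on the line. Indeed, the elements of $\mathfrak B_m$ are the superpositions of the $\chi_\lambda$, whose $m!$ amplitudes have equal modulus.

If $D_l\chi$ is odd, integration along the segment from $x$ to $s_lx$ gives the reflection relation (cf. [19])

$$\chi(x)-\chi(s_lx)=c\int_0^{x_{l+1}-x_l}\chi\big(x+s(e_l-e_{l+1})\big)\,ds .\tag{2.1}$$

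**Lemma 2.1.** *Let $I$ be a bounded interval. Every $\Psi\in L^2(W_m(I))$ has a unique extension $\chi\in L^2(I^m)$ satisfying (2.1) almost everywhere for all $l$. The integrals of $|\chi|^2$ over $I\times W_{m-1}(I)$ and over $W_{m-1}(I)\times I$ are at most $m\|\Psi\|^2$.*

Let $0<a<U$ and $I=(x,x+U)$. Freeze the particles outside $I$, let $\chi$ be the extension of $\Psi$ in the remaining ones, and set

$$(\psi_{x,a}\Psi)(X)=\chi(x+a,X\cap I).$$

For $-U<a<0$, use $I=(x-U,x)$ and $\chi(X\cap I,x+a)$. By uniqueness, $\psi_{x,a}$ does not depend on $U$.

**Definition 2.1** (Local Charges). Let $\mathfrak T$ be the set of functions $f(\lambda)=\int\check f(a)e^{ia\lambda}da$ with $\check f\in C_c^\infty$. For $f\in\mathfrak T$, set $\psi_x(f)=\int\check f(a)\psi_{x,a}\,da$ and

$$\mathsf q_f(x)=\psi_x^*\psi_x(f),\qquad \mathsf k_f(x)=(-i\partial\psi_x)^*\psi_x(f),\qquad \mathsf j_f=\mathsf k_f+\mathsf q_{\lambda f}.$$

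By uniqueness again, $\mathsf q_f[g]\chi_\lambda=\sum_ig(x_i)f(-i\partial_i)\chi_\lambda$ on ordered configurations. Hence $\mathsf q_f[1]$ has the eigenvalue $\sum_i f(\lambda_i)$. We shall see that $\mathsf j_f$ is the corresponding current.

### 2.2. Rapidity Densities and Fermi Seas

Let $\varphi(\lambda)=2c/(c^2+\lambda^2)$ and $\rho(f)=\int f\rho$.

**Definition 2.2** (Admissible Densities). A function $\rho\geq0$ is *admissible* if $\rho(1+\lambda^2)<\infty$ and $2\pi\rho\le1+\varphi*\rho$.

For such $\rho$, the operator

$$\mathcal L_\rho f=(1+\varphi*\rho)f-\varphi*(\rho f)$$

is bounded and symmetric on $L^2(\rho)$. For real $f$,

$$\rho(f\mathcal L_\rho f)=\rho(f^2)+\tfrac12\iint\varphi(\lambda-\lambda')\big(f(\lambda)-f(\lambda')\big)^2\rho(\lambda)\rho(\lambda').\tag{2.2}$$

Thus $\mathcal L_\rho\ge1$. We define the *effective velocity* $v_\rho=\mathcal L_\rho^{-1}(2\lambda)$ and the *stress* $\Pi(\rho)=\rho(\lambda v_\rho)$. One has $0\le\Pi(\rho)\le2\rho(\lambda^2)$. Since $\mathcal L_\rho1=1$, also $\rho(v_\rho)=2\rho(\lambda)$.

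For $Q>0$ and $B=[-Q,Q]$, the *dressing* of a continuous function $g$ is the solution of

$$g^{\rm dr}=g+\tfrac1{2\pi}\varphi*(1_Bg^{\rm dr}).$$

It is given by a Neumann series, because $\int\varphi=2\pi$. Set $z=1^{\rm dr}$ and $\rho_Q=1_Bz/2\pi$. This density is admissible, and the Lieb–Liniger energy [22] is defined by

$$n=\rho_Q(1),\qquad e_0(n)=\rho_Q(\lambda^2).$$

The *Fermi sea* with parameters $(n,u)$ is $\rho_{n,u}=\rho_Q(\cdot-u)$. The energy of $\rho$ relative to it is

$$\Theta_{n,u}(\rho)=\rho\big((\lambda-u)^2-\mu(n)\big)+P(n).$$

### 2.3. Main Results

We write $\langle\cdot\rangle_\tau$ for the expectation in the solution of (1.1) at time $L\tau$, and $g_L=g(\cdot/L)$.

**Assumption 1.** Along a sequence $L\to\infty$, the initial states are normalised, belong to $\mathfrak Q$, and satisfy $N+\langle H\rangle_0\le CL$.

**Theorem 2.2.** *Under Assumption 1, there are a subsequence and a measurable family $\nu_{\tau,\xi}$ of probability measures on admissible densities with the following properties. Write $\langle\!\langle\cdot\rangle\!\rangle$ for the average with respect to $\nu_{\tau,\xi}$.*

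*i) The function $\tau\mapsto\int\langle\!\langle\rho(1+\lambda^2)\rangle\!\rangle\,d\xi$ is essentially bounded.*

*ii) For $f\in\mathfrak T$, the expectations at time $L\tau$ and position $L\xi$ of $\mathsf n,\mathsf p,\mathsf q_f,\mathsf j_f$ converge as distributions on $(0,T)\times\mathbb T$ to*

$$\langle\!\langle\rho(1)\rangle\!\rangle,\qquad\langle\!\langle\rho(\lambda)\rangle\!\rangle,\qquad\langle\!\langle\rho(f)\rangle\!\rangle,\qquad\langle\!\langle\rho(fv_\rho)\rangle\!\rangle .$$

*iii) For $f\in\mathfrak T$, in the sense of distributions,*

$$\partial_\tau\langle\!\langle\rho(f)\rangle\!\rangle+\partial_\xi\langle\!\langle\rho(fv_\rho)\rangle\!\rangle+\partial_\xi V\,\langle\!\langle\rho(f')\rangle\!\rangle=0 .\tag{2.3}$$

Equation (2.3) is the measure-valued form of $\partial_\tau\rho+\partial_\xi(v_\rho\rho)=\partial_\xi V\,\partial_\lambda\rho$. The next lemma supplies the linear bound needed for the Grönwall estimate.

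**Lemma 2.3.** *For every admissible $\rho$ one has $\Theta_{n,u}(\rho)\ge0$, with equality only if $\rho=\rho_{n,u}$. Moreover,*

$$\big|\Pi\big(\rho(\cdot+u)\big)-P(n)-P'(n)(\rho(1)-n)\big|\le C\,\Theta_{n,u}(\rho),\tag{2.4}$$

*where $C$ is uniform for $u\in\mathbb R$ and $n$ in compact subsets of $(0,\infty)$.*

**Assumption 2.** The pair $(n,u)\in C^1([0,T]\times\mathbb T)$ solves (1.2), and $n>0$.

The energy of the fluctuations per unit length is

$$\mathfrak e_L(\tau)=\frac1L\Big\langle H-2\,\mathsf p[u_L]+\mathsf n\big[(u^2-\mu(n))_L\big]\Big\rangle_\tau+\int_{\mathbb T}P(n)\,d\xi ,$$

with $n$ and $u$ evaluated at time $\tau$.

**Theorem 2.4.** *Let Assumptions 1 and 2 hold. There is a constant $C$, depending only on $c$, $\min n$ and $\max n$, such that for all $\tau\in[0,T]$*

$$0\le\liminf_{L\to\infty}\mathfrak e_L(\tau)\le\limsup_{L\to\infty}\mathfrak e_L(\tau)\le e^{C\int_0^\tau\|\partial_\xi u(s)\|_\infty ds}\,\limsup_{L\to\infty}\mathfrak e_L(0).\tag{2.5}$$

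*If $\mathfrak e_L(0)\to0$, then for all $\tau\in[0,T]$, $g\in C^1(\mathbb T;\mathbb R)$ and $f\in\mathfrak T$,*

$$\Big\langle\Big|\frac1L\sum_ig(x_i/L)-\int g\,n\Big|\Big\rangle_\tau\to0,\qquad\frac{\langle\mathsf p[g_L]\rangle_\tau}{L}\to\int g\,nu,\qquad\frac{\langle\mathsf q_f[g_L]\rangle_\tau}{L}\to\int g\,\rho_{n,u}(f).$$

**Remark 2.1.** Suppose the initial density and momentum converge to $n$ and $nu$. Then $\mathfrak e_L(0)\to0$ says that $\langle H\rangle_0/L\to\int(e_0(n)+nu^2)$. This is the counterpart of the energy self-consistency in [17].

**Remark 2.2.** Such states exist for every initial profile. Let $\Xi$ be the ground state of $H-\mathsf n[\mu(n(0))_L]$ with $N=\lfloor L\int n(0)\rfloor$. Take $e^{i\sum\phi(x_i)}\Xi$, where $e^{i\phi}$ is periodic and $\phi'=u(0)_L+O(1/L)$. The Dirichlet ground-state energy per unit length converges to $e_0$ (see [22, 23]), so trial states in disjoint Dirichlet boxes give $\limsup\mathfrak e_L(0)\le0$. In particular, Theorem 2.4 covers a sudden change of trap.

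**Remark 2.3.** We obtain no rate of convergence, and Theorem 2.4 does not cover vacuum. After a shock, or at positive temperature, Theorem 2.2 still holds, but we do not prove uniqueness for (2.3) in those cases.

### Notation Adopted

- $U\ge1$ bounds the supports of the kernels in use, and all circles are long compared with $U$.
- $\mathcal N_x$ is the number of particles in $(x-3U,x+3U)$.
- Constants do not depend on $L$, but may depend on $c$, on $U$ and on test functions.
- For a form $\mathsf a$ and an operator $Z$, the product $\mathsf aZ$ is the form $(\Phi,\Psi)\mapsto\mathsf a(\Phi,Z\Psi)$.

## 3. Local Observables and Their Time Derivatives

*Proof of Lemma 2.1.* Extend $\Psi$ by zero to $W_m(\mathbb R)$, and let $\chi\in\mathfrak B_m$ be given by (B2). For almost every $x_1$, the function $\chi(x_1,\cdot)$ belongs to $\mathfrak B_{m-1}$. Applying (B2) twice gives

$$\int_{\mathbb R\times W_{m-1}(\mathbb R)}|\chi|^2=\frac{\|\chi\|^2}{(m-1)!}=m\|\Psi\|^2 .$$

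The same holds for the last variable. Restriction to $I^m$ proves existence and the bounds.

For uniqueness, let $\chi$ satisfy (2.1) and vanish on $W_m(I)$. Put $\|\chi\|_\beta=\|e^{-\beta|x|^2}\chi\|_{L^2(I^m)}$. In the variable $r=x_{l+1}-x_l$, the right-hand side of (2.1), conjugated by the weight, has a kernel bounded by

$$\tfrac c2e^{-\beta(r^2-r'^2)/2}1_{|r'|<|r|}\le\tfrac c2e^{-\beta(|r|-|r'|)^2/2}.$$

Schur's test gives $\|\chi-\chi\circ s_l\|_\beta\le C\beta^{-1/2}\|\chi\|_\beta$. Therefore $\|\chi-\chi\circ\sigma\|_\beta\le C_m\beta^{-1/2}\|\chi\|_\beta$ for every permutation $\sigma$. Restrict to $W_m(I)$ and sum over $\sigma$. This yields $\|\chi\|_\beta\le C'_m\beta^{-1/2}\|\chi\|_\beta$, so $\chi=0$. ∎

Lemma 2.1 implies

$$\int_{-U}^U\|\psi_{x,a}\Psi\|^2da\le\langle\Psi,\mathcal N_x\Psi\rangle,\qquad\|\psi_x(f)\Psi\|\le\|\check f\|_2\,\|\mathcal N_x^{1/2}\Psi\| .\tag{3.1}$$

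We also need two-particle symbols $K(\lambda,\lambda')=\iint\check K(a,b)e^{ia\lambda+ib\lambda'}da\,db$. We assume that $\check K\in L^2$ is supported in $[-U,U]^2$ and vanishes on the quadrant $\{a>0>b\}$. For $x\le y$, set

$$\psi_{x,y}(K)=\iint_{b>0}\check K\,\psi_{y,b}\psi_{x,a}+\iint_{a,b<0}\check K\,\psi_{x,a}\psi_{y,b}.$$

On a Bethe function, this applies $K(-i\partial_i,-i\partial_j)$ to the coordinates located at $x$ and $y$. Indeed, in each product the second operator involves only particles on one side of the coordinate already removed. In those variables (2.1) still holds, so the uniqueness in Lemma 2.1 applies. If $y-x>2U$, the two factors commute, and we allow arbitrary kernels in $[-U,U]^2$.

A *pair operator* is an operator of the form

$$\mathsf A=\iint_{x<y}G(x,y)\,\psi_x^*\psi_y^*\,\psi_{x,y}(K)\,dx\,dy .$$

**Proposition 3.1.** *The following bounds hold.*

*i) If $|I|=1$, then $\mathcal N_I^2\le C(1+\mathsf e[1_I])$.*

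*ii) $\|\psi_{x,y}(K)\Psi\|^2\le C\|\check K\|_2^2\,\langle\Psi,\mathcal N_x\mathcal N_y\Psi\rangle$, with an absolute constant.*

*iii) Suppose that $J$ contains the $3U$-neighbourhood of the points on which $g$ or $G$ is supported. Then $\mathsf q_f[g]$ and $\mathsf A$ commute with $\mathcal N_J$. On the subspace $\mathcal N_J=m$, their norms are at most $C\|g\|_\infty m$ and $C\|G\|_\infty m^2$, respectively.*

*Proof.* For i) we use a local exclusion argument (cf. [24]). On a square of side $h\le1$,

$$\|\Psi\|^2\le2h\int|\Psi(x,x)|^2dx+2h^2\|\partial_2\Psi\|^2 .$$

Two particles in a cell of length $h$ thus have Neumann energy at least $c_0/h$. Given $m\ge2$ particles in $I$, divide $I$ into $\lfloor m/2\rfloor$ equal cells. Every configuration contains at least $m/4$ disjoint pairs sharing a cell. Dropping all other terms, we find $\mathsf e[1_I]\ge c_0\lfloor m/2\rfloor m/4$.

For ii), consider $b>0$; the other case is symmetric. Let $Y=(y,y+U)$, enlarged by $(x-U,x+U)$ if the two intervals meet. Lemma 2.1 gives

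$$\int_0^U\|\psi_{y,b}\psi_{x,a}\Psi\|^2db\le\|\mathcal N_Y^{1/2}\psi_{x,a}\Psi\|^2 .$$

The operator $\psi_{x,a}$ either preserves $\mathcal N_Y$ or lowers it by one. Integrate in $a$, and use (3.1) and $\mathcal N_Y\le\mathcal N_y$.

Item iii) follows from (3.1), ii) and the Cauchy–Schwarz inequality in the spatial variables. ∎

Besides charges and pair operators, we use *cut-offs* $\kappa(\mathsf n[\beta])$, with $\kappa$ and $\beta$ smooth and real. The *zone* of a cut-off is the support of $\beta'$. The zone of a charge or pair operator is an interval $J$ as in iii).

**Proposition 3.2.** *Let $O$ be a product of such observables with disjoint zones, smooth weights supported in a short arc, and $\check K\in H^1$. Then*

$$\frac d{dt}\langle O\rangle=\langle\dot O\rangle+\langle i[\mathcal V,O]\rangle .$$

*The form $\dot O$ is given by Leibniz's rule, with the undifferentiated factors acting on the right, starting from*

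$$\dot{\mathsf q}_f[g]=\mathsf j_f[g'],\tag{3.2}$$

$$\dot\kappa(\Phi,\Psi)=\int\beta'(x)\big\{\langle-i\partial\psi_x\Phi,\psi_x\kappa'\Psi\rangle+\langle\psi_x\kappa'\Phi,-i\partial\psi_x\Psi\rangle\big\}dx,\tag{3.3}$$

$$\dot{\mathsf A}=\mathsf J_1[\partial_xG,K]+\mathsf J_2[\partial_yG,K]+i\int G(x,x)(\psi_x^*)^2\psi_{x,x}(DK)\,dx .\tag{3.4}$$

*Here $\kappa'=\kappa'(\mathsf n[\beta])$, $DK=(c+i\lambda-i\lambda')K$, and*

$$\mathsf J_1[\Delta,K]=\iint_{x<y}\Delta\,\big\{(-i\partial\psi_x)^*\psi_y^*\psi_{x,y}(K)+\psi_x^*\psi_y^*\psi_{x,y}(\lambda K)\big\}.$$

*The form $\mathsf J_2$ is defined likewise, with the derivative on $\psi_y$ and with $\lambda'K$.*

*Proof.* Cut the circle outside the arc, and let $\chi$ be a finite combination of Bethe functions. On $W$ one has $O\chi=\sum_\alpha G_\alpha\chi_\alpha$. Each $G_\alpha$ is a product of weights and cut-offs, and each $\chi_\alpha$ is a Fourier multiplier applied to $\chi$. Since the multipliers commute with the Laplacian, $OH\chi=-\sum_\alpha G_\alpha\sum_i\partial_i^2\chi_\alpha$. Green's formula shows that $i\mathfrak h(\Phi,O\chi)-i\langle\Phi,OH\chi\rangle$ equals

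$$\sum_{\alpha,i}\int_W\partial_iG_\alpha\Big[\overline{(-i\partial_i\Phi)}\,\chi_\alpha+\bar\Phi\,(-i\partial_i\chi_\alpha)\Big]+i\sum_l\int_{\Sigma_l}\bar\Phi\sum_\alpha G_\alpha D_l\chi_\alpha .$$

The terms at the cut cancel by periodicity.

The first sum gives (3.2), (3.3), $\mathsf J_1$ and $\mathsf J_2$. On $\Sigma_l$ the particles $l$ and $l+1$ have the same weights. Hence the terms that involve at most one of them combine into a multiplier commuting with $s_l$. Applied to the odd function $D_l\chi$, this multiplier gives zero on $\Sigma_l$. Only the term of a pair operator with indices $(l,l+1)$ remains, which gives the last term of (3.4).

For fixed $N$ and $L$, all these forms are continuous on $\mathfrak Q$ by Proposition 3.1. The Bethe functions are total in $\mathfrak Q$, and $e^{itH}\Psi(t)$ is $C^1$ with values in $\mathfrak Q$. The claim follows. ∎

We now choose $K$ so that the boundary term in (3.4) reproduces the current. Let $\zeta(s)=1$ for $s\le0$ and $\zeta(s)=e^{-cs}$ on $[0,M]$. Let $\zeta$ decrease linearly to $0$ on $[M,M+1]$ and vanish afterwards. For $f\in\mathfrak T$, set

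$$\check K_M(a,b)=\check f(a+b)\big(\zeta(b)-\zeta(-a)\big),\qquad\varphi_M(\lambda)=\int\zeta(|s|)e^{is\lambda}ds .$$

This kernel is Lipschitz, compactly supported, and zero on $\{a>0>b\}$. Also, $\varphi_M\to\varphi$ in $H^1(\mathbb R)$ as $M\to\infty$.

**Proposition 3.3.** *One has*

$$K_M(\lambda,\lambda')-K_M(\lambda',\lambda)=\varphi_M(\lambda-\lambda')\big(f(\lambda)-f(\lambda')\big).\tag{3.5}$$

*Moreover, there is a symbol $E_M$ with $\|\check E_M\|_2\le C_fe^{-cM}$ such that, for smooth $w$ supported in a short arc,*

$$i\int w\,(\psi_x^*)^2\psi_{x,x}(DK_M-E_M)\,dx=\mathsf j_f[w]-2\mathsf q_{\lambda f}[w]+i\mathsf q_f[w'].\tag{3.6}$$

*Proof.* The left-hand side of (3.5) has the kernel $\check f(a+b)(\zeta(|b|)-\zeta(|a|))$, which proves (3.5).

On kernels, $D$ acts as $c-\partial_a+\partial_b$. Furthermore $c\zeta+\zeta'=c1_{s<0}+\epsilon_M$, with $|\epsilon_M|\le(1+c)e^{-cM}1_{[M,M+1]}$. Put $\check E_M=\check f(a+b)(\epsilon_M(b)-\epsilon_M(-a))$. Then $DK_M-E_M$ has the kernel

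$$c\check f(a+b)\big(1_{a,b<0}-1_{a,b>0}\big).$$

For a Bethe function $\chi$ and $x\in\Sigma_l$, this multiplier gives

$$-c\int\check f(s)\int_0^s\chi\big(x+ae_l+(s-a)e_{l+1}\big)\,da\,ds=\big(f(-i\partial_l)-f(-i\partial_{l+1})\big)\chi(x),$$

by (2.1) at the point $x+se_{l+1}$. The divergence theorem therefore turns the left-hand side of (3.6) into

$$i\sum_k\int_W\partial_k\big[\bar\Phi\,w(x_k)f(-i\partial_k)\chi\big]=\big(\mathsf k_f[w]+i\mathsf q_f[w']-\mathsf q_{\lambda f}[w]\big)(\Phi,\chi).$$

Both sides of (3.6) are $L^2$-continuous in the second argument, so the identity extends to all vectors. ∎

**Corollary 3.4.** *Under Assumption 1, $\langle H\rangle_\tau\le CL$ on $[0,T]$. For smooth $g$ and $f\in\mathfrak T$,*

$$\frac d{d\tau}\langle H\rangle_\tau=-2\langle\mathsf p[(\partial_\xi V)_L]\rangle_\tau,\qquad\frac d{d\tau}\langle\mathsf n[g_L]\rangle_\tau=2\langle\mathsf p[(g')_L]\rangle_\tau,$$

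$$\frac d{d\tau}\langle\mathsf q_f[g_L]\rangle_\tau=\big\langle\mathsf j_f[(g')_L]-\mathsf q_{f'}[(g\,\partial_\xi V)_L]\big\rangle_\tau+O(1).\tag{3.7}$$

*Proof.* The first two identities are the usual balance laws. The energy bound follows from the first, since $|\mathsf p[g]|\le\|g\|_\infty(H+N)$.

For (3.7), use (3.2) and a partition of unity, and expand $V$ to first order around $x/L$. The constant term commutes with $\mathsf q_f(x)$. Multiplication by $\sum x_i$ preserves (2.1), so $i[\sum x_i,\mathsf q_f(x)]=-\mathsf q_{f'}(x)$. The Taylor remainder is bounded by $CL^{-2}\mathcal N_x$. By (3.1) and Proposition 3.1 i), it contributes $O(L^{-1})$ to the $t$-derivative after integration in $x$. ∎

## 4. Properties of Fermi Seas

Fix $Q>0$. For an admissible $\rho$, define the hole density and the signed density of fluctuations by

$$\rho_h=\frac{1+\varphi*\rho}{2\pi}-\rho\ge0,\qquad\eta=1_{B^c}\rho-1_B\rho_h .$$

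The difference $\delta=\rho-\rho_Q$ satisfies $\delta-\frac1{2\pi}1_B\,\varphi*\delta=\eta$. Hence, for every continuous $g$ of at most quadratic growth,

$$\delta(g)=\eta(g^{\rm dr}).\tag{4.1}$$

**Proposition 4.1.** *The map $Q\mapsto n$ is a smooth diffeomorphism of $(0,\infty)$, and $\mu'(n)>0$. The function $\varepsilon=(\lambda^2-\mu)^{\rm dr}$ has the sign of $\lambda^2-Q^2$, and $|\varepsilon|\ge|\lambda^2-Q^2|$. Finally, $v_{\rho_Q}=\varepsilon'/z$ and $\Pi(\rho_Q)=P(n)$.*

*Proof.* Smoothness in $Q$ follows by rescaling $B$ to $[-1,1]$. Apply (4.1) to $\rho_{Q'}$ and let $Q'\downarrow Q$. For even $g$ this gives

$$\frac d{dQ}\rho_Q(g)=\frac1\pi z(Q)\,g^{\rm dr}(Q).$$

Thus $dn/dQ=z(Q)^2/\pi\ge1/\pi$, and $\mu=(\lambda^2)^{\rm dr}(Q)/z(Q)$. In particular, $\varepsilon(\pm Q)=0$.

Differentiating the equation for $\varepsilon$ now gives $\varepsilon'=(2\lambda)^{\rm dr}$ and $\partial_Q\varepsilon=-z\,d\mu/dQ$. On odd functions, the dressing kernel is proportional to $\varphi(\lambda-\lambda')-\varphi(\lambda+\lambda')$, which is non-negative for $\lambda,\lambda'\ge0$. So $\varepsilon'\ge2\lambda$ for $\lambda\ge0$, which proves the claims on $\varepsilon$. Differentiating $\varepsilon(Q)=0$ yields $d\mu/dQ=\varepsilon'(Q)/z(Q)>0$.

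Since $1+\varphi*\rho_Q=z$, the function $\varepsilon'/z$ solves $\mathcal L_{\rho_Q}v=2\lambda$ on all of $\mathbb R$. By the symmetry of the dressing,

$$\Pi(\rho_Q)=\frac1{2\pi}\int_B\lambda\varepsilon'=-\frac1{2\pi}\int_B\varepsilon=-\rho_Q(\lambda^2-\mu)=P.\qquad∎$$

*Proof of Lemma 2.3.* Translating $\lambda$, we may assume $u=0$. By (4.1) and Proposition 4.1,

$$\Theta:=\Theta_{n,0}(\rho)=\int|\varepsilon||\eta|\ge\int|\lambda^2-Q^2||\eta| .\tag{4.2}$$

So $\Theta$ counts particles and holes, weighted by their energies. Identity (4.1) also gives $\|\delta\|_1\le C\|\eta\|_1$, and the first claim follows.

Next, $|\eta|\le(1+\varphi*\rho)/2\pi\le C(1+\|\eta\|_1)$. Separating the region within distance $s$ of $\pm Q$, we obtain

$$\|\eta\|_1\le Cs(1+\|\eta\|_1)+C\Theta/s .$$

Choosing $s$ to be a small multiple of $\min\{1,\sqrt\Theta\}$ gives $\|\delta\|_1\le C(\sqrt\Theta+\Theta)$. If $\Theta\ge1$, then $\rho(1+\lambda^2)\le C\Theta$, and (2.4) follows from $0\le\Pi(\rho)\le2\rho(\lambda^2)$.

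Let $\Theta\le1$, and put $v_0=\varepsilon'/z$. This function is smooth, odd and Lipschitz. Set

$$R=2\lambda-\mathcal L_\rho v_0=-\int\varphi(\cdot-\lambda')\big(v_0(\cdot)-v_0(\lambda')\big)\delta(\lambda')\,d\lambda' .$$

Then $\|R\|_\infty\le C\|\delta\|_1$. Completing the square,

$$\Pi(\rho)=2\rho(\lambda v_0)-\tfrac12\rho(v_0\mathcal L_\rho v_0)+\tfrac12\rho(R\,\mathcal L_\rho^{-1}R).$$

The last term is at most $\rho(1)\|R\|_\infty^2\le C\Theta$. By (2.2), the other two form a quadratic polynomial in $\rho$. Its quadratic part has the bounded kernel $-\frac14\varphi(\lambda-\lambda')(v_0(\lambda)-v_0(\lambda'))^2$. Hence

$$\Pi(\rho)=P+\delta(w)+O(\Theta),$$

where $w$ is smooth, even and of at most quadratic growth.

Let $\sigma=w^{\rm dr}(Q)/z(Q)$. The function $(w-\sigma)^{\rm dr}$ vanishes at $\pm Q$, so it is bounded by $C|\lambda^2-Q^2|$. By (4.1) and (4.2), $|\delta(w)-\sigma\delta(1)|\le C\Theta$.

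This proves (2.4) with $\sigma$ in place of $P'(n)$. To identify $\sigma$, take $\rho=\rho_{n',0}$. Then $\Pi=P(n')$ and $\Theta=O(|n'-n|^2)$, so $\sigma=P'(n)$. All constants are locally uniform in $Q$. ∎

## 5. The Currents in the Thermodynamic Limit

### 5.1. Local Averages

Fix a free ultrafilter on the sequence of lengths, and write $\lim_L$ for the limit along it. Fix $0\le\gamma\in C_c^\infty((0,T)\times\mathbb T)$ with integral $1$. For a form $O$ located in a bounded interval, define

$$\mathbb E[O]=\lim_L\iint\gamma(\tau,\xi)\,\big\langle O\text{ translated by }L\xi\big\rangle_\tau\,d\tau\,d\xi,\qquad\|Z\|_{\mathbb E}^2=\mathbb E[Z^*Z+ZZ^*].$$

All forms below are dominated by a multiple of $1+\mathsf e[1_I]$, for some bounded $I$. Since $\gamma$ varies on the scale $L$, the functional $\mathbb E$ is translation invariant on them. Corollary 3.4 and Proposition 3.1 i) give

$$\mathbb E\big[\mathsf e[1_I]\big]\le C|I|,\qquad\|\mathcal N_I\|_{\mathbb E}\le C(1+|I|).\tag{5.1}$$

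If a bounded operator $Y$ commutes with $\mathcal N_I$, the Cauchy–Schwarz inequality yields

$$\mathbb E[Y^*\mathcal N_IY]\le\|\mathcal N_I\|_{\mathbb E}\,\|Y\|\,\|Y\|_{\mathbb E}.\tag{5.2}$$

Let $O$ be as in Proposition 3.2, with $L$-independent weights and bounded uniformly in $N$. Then

$$\mathbb E[\dot O]=0 .\tag{5.3}$$

Indeed, the time derivative contributes $O(1/L)$ after integration by parts against $\gamma$. Also, $O$ acts in a bounded interval $I$ and conserves $\mathcal N_I$, while $V$ oscillates by $O(1/L)$ on $I$. So the commutator with $\mathcal V$ contributes $O(1/L)$ as well.

From now on, intervals named $I$ or $J$ have integer endpoints. By joining the endpoints of $J$, identify $\mathcal F(J)$ with the Fock space of a circle. Define the measure-valued observable

$$\rho_J=\frac1{|J|}\sum_i\delta_{\lambda_i},$$

which is diagonal in the basis (B1) of that circle. Set $\mathsf q_1=\mathsf n$ and $g^{r,y}=r^{-1}g((\cdot-y)/r)$.

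**Lemma 5.1.** *For $f\in\mathfrak T\cup\{1\}$,*

$$\big\|\rho_J(f)-|I|^{-1}\mathsf q_f[1_I]\big\|_{\mathbb E}\to0\qquad\text{as }|I|,|J|\to\infty,$$

*uniformly in the positions of the intervals. The same holds with $|I|^{-1}1_I$ replaced by $g^{r,y}$, where $g$ is continuous and compactly supported, $\int g=1$, and $r\to\infty$.*

*Proof.* The unit translation is an isometry for $\|\cdot\|_{\mathbb E}$. By von Neumann's ergodic theorem, $|I|^{-1}\mathsf q_f[1_I]$ converges in the associated Hilbert space to an invariant vector. The convergence is therefore uniform in the position of $I$.

The operator $|J|\rho_J(f)$ is the total charge of the small circle. It differs from $\mathsf q_f[1_J]$ only near the endpoints of $J$. By Proposition 3.1 iii) and (5.1), the difference is bounded in $\|\cdot\|_{\mathbb E}$, independently of $J$. General weights follow by approximation with step functions. ∎

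Let $\mathfrak X$ be the space of pairs $(m,\rho)$, where $\rho$ is a positive measure with $\rho(1)\le m<\infty$, endowed with the vague topology in $\rho$. The sets $\{m\le m_0\}$ are compact. For $F\in C_c(\mathfrak X)+\mathbb C$, put $F_J=F(\rho_J(1),\rho_J)$.

Observables in disjoint intervals commute. Hence Lemma 5.1 and uniform continuity give $\|F_J-F_{J'}\|_{\mathbb E}\to0$ as $|J|,|J'|\to\infty$. For overlapping intervals, compare both with a third one. We may thus define a measure $\nu$ on $\mathfrak X$ by

$$\int F\,d\nu=\lim_{|J|\to\infty}\mathbb E[F_J].$$

By (5.1), $\nu$ is a probability measure, and the convergence extends to continuous $F$ of linear growth in $m$. In particular,

$$\mathbb E[\mathsf q_f(0)]=\int\rho(f)\,d\nu,\qquad\mathbb E[\mathsf n(0)]=\int m\,d\nu .$$

**Lemma 5.2.** *Let $f\in\mathfrak T$ be real, with $f\le\alpha_2\lambda^2+\alpha_1\lambda+\alpha_0$ and $\alpha_2\ge0$. For every continuous $g\ge0$ on $[0,T]\times\mathbb T$,*

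$$\limsup_{L\to\infty}\ \sup_\tau\ \frac1L\operatorname{Re}\big\langle(\mathsf q_f-\alpha_2\mathsf e-\alpha_1\mathsf p-\alpha_0\mathsf n)[g(\tau)_L]\big\rangle_\tau\le0 .$$

*Proof.* Let $0\le\vartheta\le1$ be a $1$-Lipschitz function that vanishes outside $J=[0,\ell]$ and equals $1$ on $[1,\ell-1]$. Second quantise the isometry $\phi\mapsto\vartheta\phi\oplus\sqrt{1-\vartheta^2}\phi$ and trace out the second factor (see [21]). This gives a state on $\mathcal F(J)$, whose normal-ordered expectations are the original ones with $\psi_x$ replaced by $\vartheta(x)\psi_x$. It has finite energy on the circle of length $\ell$, and it agrees with the original state on $[1,\ell-1]$.

On that circle, (B1) gives $(\mathsf q_f-\alpha_2\mathsf e-\alpha_1\mathsf p-\alpha_0\mathsf n)[1]\le0$. Returning to the original state on $J$ costs at most a constant times the energy and the particle number in a fixed neighbourhood of the endpoints. Average over the translates of $J$ with weight $g$, and divide by $\ell$. Then let $L\to\infty$ and afterwards $\ell\to\infty$. ∎

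**Proposition 5.3.** *For $\nu$-almost every $(m,\rho)$, the measure $\rho$ is admissible and $m=\rho(1)$. Moreover,*

$$\int\rho(\lambda)\,d\nu=\mathbb E[\mathsf p(0)],\qquad\int\rho(\lambda^2)\,d\nu\le\mathbb E[\mathsf e(0)].$$

*Proof.* Let $w=\alpha_2\lambda^2+\alpha_1\lambda+\alpha_0$ with $\alpha_2>0$. Apply Lemma 5.2 to uniform approximations in $\mathfrak T$ of compactly supported truncations of $w$. By monotone convergence,

$$\int\rho(w)\,d\nu\le\mathbb E\big[(\alpha_2\mathsf e+\alpha_1\mathsf p+\alpha_0\mathsf n)(0)\big].$$

This gives the energy inequality. Letting $\alpha_2\to0$ gives the momentum identity and $\int\rho(1)\,d\nu=\int m\,d\nu$.

The counting function $|J|\lambda+\sum_j2\arctan((\lambda-\lambda_j)/c)$ has derivative $|J|(1+\varphi*\rho_J)$. Its values at the rapidities are $2\pi$-separated. Thus

$$2\pi\rho_J\big((a,b)\big)\le\int_a^b(1+\varphi*\rho_J)+\frac{2\pi}{|J|}\qquad\text{for all }a<b .$$

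For a fixed value of the last term, these inequalities define a closed subset of $\mathfrak X$. They therefore pass to the limit. ∎

### 5.2. Conditioning on the Rapidities

**Lemma 5.4.** *There is a measurable map $\rho\mapsto j_\rho\in H^{-1}(\mathbb R)$, with $\int\|j_\rho\|_{H^{-1}}d\nu<\infty$, having the following property. Let $f\in\mathfrak T$ and $F\in C_c(\mathfrak X)+\mathbb C$. Let $I_r,J_r$ be intervals whose lengths and mutual distance diverge. Let $Z_r$ be uniformly bounded operators that commute with $\mathcal N_x$ for $x\in I_r$ and satisfy $\|Z_r-F_{J_r}\|_{\mathbb E}\to0$. Then*

$$\mathbb E\big[|I_r|^{-1}\mathsf j_f[1_{I_r}]Z_r\big]\to\int j_\rho(f)F\,d\nu .$$

*Proof.* If $Y$ commutes with $\mathcal N_x$ for $x\in[0,1]$, then (3.1), (5.1) and (5.2) give

$$\big|\mathbb E[\mathsf k_f[1_{[0,1]}]Y]\big|\le C\big(\|Y\|\,\|Y\|_{\mathbb E}\big)^{1/2}.\tag{5.4}$$

Hence $\mathbb E[\mathsf k_f[1_{[0,1]}]F_J]$ has a limit as $|J|\to\infty$, with $J$ at distance more than $3U$ from $[0,1]$. The limit is independent of the position of $J$.

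Consider a finite sum $w(a,\rho)=\sum_s\check f_s(a)F_s(\rho)$ supported in $|a|\le U$. The spectral projections of $\rho_J$ commute with the operators $\psi_{x,a}$ that occur. Applying (3.1) in each spectral subspace, we find

$$\Big|\sum_s\mathbb E\big[\mathsf k_{f_s}[1_{[0,1]}](F_s)_J\big]\Big|\le CU^{1/2}\,\mathbb E\big[\|w(\cdot,\rho_J)\|_2^4\big]^{1/4},$$

with $C$ independent of $U$. The limiting functional is therefore represented by a function $k(a,\rho)$, whose norm in $L^{4/3}(\nu;L^2(-U,U))$ is at most $CU^{1/2}$.

Summing over dyadic $U$ shows that $(1+|a|)^{-1}k\in L^{4/3}(\nu;L^2(\mathbb R))$. Define

$$j_\rho(f)=\int\check f(a)\,k(a,\rho)\,da+\rho(\lambda f).$$

This is continuous on $H^1(\mathbb R)$, with integrable norm. The claimed convergence follows from (5.4) and translation invariance for $\mathsf k_f$, and from Lemma 5.1 for $\mathsf q_{\lambda f}$. ∎

### 5.3. The Effective Velocity

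**Proposition 5.5.** *For $\nu$-almost every $\rho$, one has $j_\rho(f)=\rho(fv_\rho)$ for all $f\in H^1(\mathbb R)$.*

*Proof.* We apply (5.3) to a pair operator multiplied by a function of the charges.

*Step 1: the observable.* Take a real smooth $g$ supported in $[-\frac18,\frac18]$, with $\int g^2=1$. Take a smooth $\beta\ge0$ supported in $[-1,1]$, constant and positive on $[-\frac14,\frac14]$, with $\int\beta=1$. Let

$$F=\prod_{s=1}^{S}\kappa_s(m)\rho(f_s),\qquad\kappa_s\in C_c^\infty(\mathbb R;\mathbb R),\quad f_s\in\mathfrak T,\quad S\ge1,$$

where some of the factors $\rho(f_s)$ may be omitted. By the Stone–Weierstrass theorem, these functions span a dense subspace of $C_0(\mathfrak X)$.

For a large integer $r$, put $\ell=r^2$, $J=[-3\ell,-2\ell]$ and

$$B_r=\prod_{s=1}^S\kappa_s\big(\mathsf n[\beta^{\ell,3s\ell}]\big)\,\mathsf q_{f_s}\big[(g^2)^{\ell,3s\ell}\big],$$

with the same omissions. The factors commute with each other and with $\rho_J$, and they are uniformly bounded by Proposition 3.1 iii). Since $\kappa_s(m)$ and $m\kappa_s(m)$ are Lipschitz, Lemma 5.1 gives $\|B_r-F_J\|_{\mathbb E}\to0$.

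Choose $\kappa\in C_c^\infty$ equal to $1$ near all the values that $m$ takes on the support of $F$. Put $\kappa_r=\kappa(\mathsf n[\beta^{r,0}])$ and $Z_r=\kappa_rB_r$. By Lemma 5.1,

$$\|Z_r-F_J\|_{\mathbb E}\to0,\qquad\|\kappa_r'B_r\|_{\mathbb E}\to0 .\tag{5.5}$$

Fix $f\in\mathfrak T$ and $M\ge1$. Let $\mathsf A_r$ be the pair operator with symbol $K_M$ and weight $r^{-1}g(x/r)g(y/r)$. Then $O_r=\mathsf A_rZ_r$ satisfies $\|O_r\|\le Cr$ and $\mathbb E[\dot O_r]=0$. We compute the limit of each term as $r\to\infty$.

*Step 2: derivatives of $B_r$ and $\kappa_r$.* Differentiating a charge in $B_r$ produces a current with a weight of size $\ell^{-2}$, on an interval of length $O(\ell)$. The other factors have norm $O(r)$. By (3.1) and (5.1), this contributes $O(r/\ell)$.

Now differentiate a cut-off at scale $R\in\{r,\ell\}$. The other factors commute with $\psi_x$ in its zone, so they can be moved to the vector that carries no derivative in (3.3). By (5.1) and (5.2), the contribution is at most

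$$CR^{-1}\big(\|Y\|\,\|Y\|_{\mathbb E}\big)^{1/2},$$

where $Y$ is $O_r$ with that cut-off replaced by its derivative. In both cases $\|Y\|\le Cr$. For $R=\ell$ the contribution is $O(r/\ell)$. For $R=r$, (5.5) gives $\|Y\|_{\mathbb E}=o(r)$, so it is $o(1)$.

*Step 3: the boundary term.* Apply (3.6) with $w=(g^2)^{r,0}$. The term $\mathsf q_f[w']$ contributes $O(1/r)$. Approximating $g^2$ by step functions and using Lemmas 5.1 and 5.4, the two main terms converge to

$$\int\big[j_\rho(f)-2\rho(\lambda f)\big]F\,d\nu .$$

For the term containing $E_M$, use $c(\psi_x^*)^2\psi_x^2\le\mathsf e(x)$, Proposition 3.1 ii) and (5.1), with $U=M+O(1)$. It is bounded by $CMe^{-cM}$, with $C$ independent of $r$ and $M$.

*Step 4: the bulk terms.* For $\Delta$ supported in $[-\frac18,\frac18]^2\cap\{x<y\}$, we claim that

$$\big|\mathbb E\big[\mathsf J_1[r^{-2}\Delta(\cdot/r,\cdot/r),K]\,Z_r\big]\big|\le C\|\Delta\|_2\|\check K\|_{H^1},\tag{5.6}$$

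uniformly for large $r$. Indeed, $Z_r$ vanishes unless there are at most $Cr$ particles in $[-r/4,r/4]$. The form conserves this number, so we may impose the same restriction on the left vector $\Psi$. Under this restriction, (5.1) gives the bound $Cr^2$ for the $\mathbb E$-average of

$$\iint_{|x|,|y|\le r/8}\big(\|\psi_y\partial\psi_x\Psi\|^2+\|\psi_y\psi_x\Psi\|^2\big)\,dx\,dy .$$

By Proposition 3.1 ii), the averages of $\|\psi_{x,y}(K)Z_r\Psi\|^2$ and $\|\psi_{x,y}(\lambda K)Z_r\Psi\|^2$ are at most $C\|\check K\|_{H^1}^2$. The Cauchy–Schwarz inequality proves (5.6).

By (5.6), we may approximate $\Delta$ by step functions on rectangles $I_1\times I_2$ away from the diagonal, rounding the endpoints of $rI_1$ and $rI_2$ to integers. On such rectangles, we may also approximate $K$ by finite sums of products $f_1(\lambda)f_2(\lambda')$, with $f_1,f_2\in\mathfrak T$ and kernels in a fixed compact set. For one rectangle and one product, the form in (5.6) is

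$$r^{-1}\mathsf j_{f_1}[1_{rI_1}]\cdot r^{-1}\mathsf q_{f_2}[1_{rI_2}]\,Z_r .$$

The operator $r^{-1}\mathsf q_{f_2}[1_{rI_2}]Z_r$ is uniformly bounded. By Lemma 5.1 and (5.5), it is asymptotic in $\|\cdot\|_{\mathbb E}$ to $|I_2|(\rho(f_2)F)_J$. Lemma 5.4 then gives the limit $|I_1||I_2|\int j_\rho(f_1)\rho(f_2)F\,d\nu$.

The same argument applies to $\mathsf J_2$. Since

$$\iint_{x<y}g'(x)g(y)=1,\qquad\iint_{x<y}g(x)g'(y)=-1,$$

the two bulk terms together converge to

$$\int j_\rho\Big(\int\big[K_M(\cdot,\lambda')-K_M(\lambda',\cdot)\big]\rho(\lambda')\,d\lambda'\Big)F\,d\nu .$$

*Step 5: conclusion.* Let $\mathcal L_\rho^M$ be $\mathcal L_\rho$ with $\varphi$ replaced by $\varphi_M$. Adding all the terms and using (3.5), we obtain

$$\Big|\int\big[j_\rho(\mathcal L^M_\rho f)-2\rho(\lambda f)\big]F\,d\nu\Big|\le CMe^{-cM}.$$

As $M\to\infty$, $\mathcal L_\rho^Mf\to\mathcal L_\rho f$ in $H^1$, uniformly on the support of $F$. Since $F$ ranges over a total set, almost every $\rho$ satisfies

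$$j_\rho(\mathcal L_\rho f)=2\rho(\lambda f).$$

This holds first for a countable dense set of $f$, and then for all $f\in H^1$ by continuity.

Given $h\in H^1$, the map $f\mapsto(h+\varphi*(\rho f))/(1+\varphi*\rho)$ is a strict contraction on bounded continuous functions. Its fixed point belongs to $H^1$ and solves $\mathcal L_\rho f=h$. Therefore

$$j_\rho(h)=2\rho(\lambda f)=\rho(f\mathcal L_\rho v_\rho)=\rho(hv_\rho).\qquad∎$$

*Proof of Theorem 2.2.* Extended by homogeneity, the map $\gamma\mapsto\nu$ is positive and additive, and the total mass of $\nu$ is $\iint\gamma$. Disintegration gives $\nu=\iint\gamma\,\nu_{\tau,\xi}\,d\tau\,d\xi$.

Item i) and the first three limits in ii) follow from Proposition 5.3. The fourth follows from Lemma 5.4 with $F=1$ and Proposition 5.5. Dividing (3.7) by $L$ and passing to the limit gives iii). By the uniform bounds, it suffices to check ii) on countably many test functions, so the ultrafilter can be replaced by a subsequence. ∎

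## 6. Growth Control of Particle–Hole Fluctuations

Fix any free ultrafilter, and let $\nu_{\tau,\xi}$ be as in Section 5. Define

$$E(\tau)=\lim_L\frac{\langle H\rangle_\tau}L,\qquad\int g\,\tilde n(\tau)=\lim_L\frac{\langle\mathsf n[g_L]\rangle_\tau}L,\qquad\int g\,\tilde p(\tau)=\lim_L\frac{\langle\mathsf p[g_L]\rangle_\tau}L .$$

By Corollary 3.4, the expectations of $H$, $\mathsf n[g_L]$ and $\mathsf q_f[g_L]$, divided by $L$, are Lipschitz in $\tau$ uniformly in $L$ when $g$ is smooth.

To treat the momentum, take a real $f\in\mathfrak T$ with $f(0)=0$ and $f'(0)=1$, and put $f_\epsilon(\lambda)=f(\epsilon\lambda)/\epsilon$. Then

$$|f_\epsilon-\lambda|\le C\epsilon\lambda^2,\qquad|f_\epsilon|\le C|\lambda|,\qquad|f_\epsilon'|\le C .$$

By Lemma 5.2 applied to $\pm f_\epsilon$, the expectations of $\mathsf p[g_L]/L$ and $\operatorname{Re}\mathsf q_{f_\epsilon}[g_L]/L$ asymptotically differ by at most $C\epsilon\|g\|_\infty$, uniformly in $\tau$.

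All three limits are therefore uniform and continuous in $\tau$. In particular, $\mathfrak e(\tau)=\lim_L\mathfrak e_L(\tau)$ is continuous on $[0,T]$.

**Lemma 6.1.** *For almost every $\tau$,*

$$0\le\int\langle\!\langle\Theta_{n,u}\rangle\!\rangle\,d\xi\le\mathfrak e(\tau),\qquad\mathfrak e'(\tau)\le C\|\partial_\xi u(\tau)\|_\infty\,\mathfrak e(\tau).$$

*Moreover, $\mathfrak e$ is Lipschitz.*

*Proof.* By Proposition 5.3, almost everywhere,

$$\tilde n=\langle\!\langle\rho(1)\rangle\!\rangle,\qquad\tilde p=\langle\!\langle\rho(\lambda)\rangle\!\rangle,\qquad E\ge\int\langle\!\langle\rho(\lambda^2)\rangle\!\rangle\,d\xi .$$

Together with Lemma 2.3, this gives the first claim, because

$$\mathfrak e=E+\int\big[-2u\tilde p+(u^2-\mu)\tilde n+P\big]d\xi .$$

Insert $f_\epsilon$ in (2.3) and let $\epsilon\to0$. Dominated convergence applies, since $|\rho(f_\epsilon v_\rho)|\le C\rho(\lambda^2)$. With Corollary 3.4, we obtain

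$$E'=-2\int\tilde p\,\partial_\xi V,\qquad\partial_\tau\tilde n+2\partial_\xi\tilde p=0,\qquad\partial_\tau\tilde p+\partial_\xi\langle\!\langle\Pi\rangle\!\rangle=-\tilde n\,\partial_\xi V .$$

These equations may be tested against $C^1$ functions. Write $\sigma=P'(n)=n\mu'(n)$. Equations (1.2) give

$$\partial_\tau u=-\partial_\xi(u^2+\mu+V),\qquad\partial_\tau\mu=-2u\,\partial_\xi\mu-2\sigma\,\partial_\xi u,\qquad dP=n\,d\mu .$$

We differentiate $\mathfrak e$ and collect terms. The force cancels. The coefficient of $\tilde p$ is $8u\,\partial_\xi u$, and that of $\tilde n$ is $(2\sigma-4u^2)\partial_\xi u$. After an integration by parts, $\int\partial_\tau P=2\int(P-\sigma n)\partial_\xi u$. Thus

$$\mathfrak e'=-2\int\partial_\xi u\,\Big[\langle\!\langle\Pi\rangle\!\rangle-4u\tilde p+2u^2\tilde n-P-\sigma(\tilde n-n)\Big]d\xi ,$$

which is a bounded function of $\tau$.

The effective velocity of $\rho(\cdot+u)$ is $v_\rho(\cdot+u)-2u$, and $\rho(v_\rho)=2\rho(\lambda)$. Hence

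$$\Pi\big(\rho(\cdot+u)\big)=\Pi(\rho)-4u\rho(\lambda)+2u^2\rho(1).$$

The square bracket is therefore the average of the expression estimated in (2.4). Lemma 2.3 and the first claim complete the proof. ∎

*Proof of Theorem 2.4.* By Lemma 6.1, continuity and Grönwall's inequality,

$$0\le\mathfrak e(\tau)\le\mathfrak e(0)\,e^{C\int_0^\tau\|\partial_\xi u(s)\|_\infty ds}\qquad\text{for all }\tau\in[0,T].$$

The ultrafilter was arbitrary, so (2.5) follows.

Suppose now that $\mathfrak e_L(0)\to0$. Then $\mathfrak e=0$, and Lemma 2.3 shows that $\nu_{\tau,\xi}$ is the point mass at $\rho_{n,u}$ almost everywhere. This identifies the limits of the expectations of $\mathsf p$ and $\mathsf q_f$ for almost every $\tau$. By continuity, it identifies them for every $\tau$.

It remains to treat

$$X_L(\tau)=\Big\langle\Big|L^{-1}\mathsf n[g_L]-\int g\,n\Big|\Big\rangle_\tau .$$

The function of the configuration under the expectation has gradient of length at most $CL^{-2}\sqrt N$. The energy bound then shows that $X_L$ is Lipschitz in $\tau$, uniformly in $L$.

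For a fixed interval $J$,

$$L^{-1}\mathsf n[g_L]=\int g(\xi)\,\rho_{J+L\xi}(1)\,d\xi+O(|J|/L).$$

Let $L\to\infty$ along the ultrafilter, and then $|J|\to\infty$. By the definition of $\nu_{\tau,\xi}$ and the second-moment bound (5.1),

$$\lim_L\int_0^TX_L\,d\tau\le\|g\|_\infty\iint\big\langle\!\big\langle|\rho(1)-n|\big\rangle\!\big\rangle\,d\tau\,d\xi=0 .$$

Equicontinuity gives $\lim_LX_L(\tau)=0$ for every $\tau$. Since none of these limits depends on the ultrafilter, the whole sequence converges. ∎

## References

1. R. Adami, F. Golse, A. Teta, *Rigorous derivation of the cubic NLS in dimension one*, J. Stat. Phys. 127 (2007).
2. A. Aggarwal, *Effective velocities in the Toda lattice*, arXiv preprint (2025).
3. T. Bargheer, N. Beisert, F. Loebbert, *Boosting nearest-neighbour to long-range integrable spin chains*, J. Stat. Mech. (2008).
4. N. Benedikter, G. de Oliveira, B. Schlein, *Quantitative derivation of the Gross–Pitaevskii equation*, Comm. Pure Appl. Math. 68 (2015).
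5. B. Bertini, M. Collura, J. De Nardis, M. Fagotti, *Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents*, Phys. Rev. Lett. 117 (2016).
6. C. Boldrighini, R. L. Dobrushin, Yu. M. Sukhov, *One-dimensional hard rod caricature of hydrodynamics*, J. Stat. Phys. 31 (1983).
7. M. Borsi, B. Pozsgay, L. Pristyák, *Current operators in Bethe ansatz and generalized hydrodynamics: an exact quantum-classical correspondence*, Phys. Rev. X 10 (2020).
8. Y. Brenier, C. De Lellis, L. Székelyhidi Jr., *Weak-strong uniqueness for measure-valued solutions*, Comm. Math. Phys. 305 (2011).
9. O. A. Castro-Alvaredo, B. Doyon, T. Yoshimura, *Emergent hydrodynamics in integrable quantum systems out of equilibrium*, Phys. Rev. X 6 (2016).
10. D. A. Croydon, M. Sasada, *Generalized hydrodynamic limit for the box-ball system*, Comm. Math. Phys. 383 (2021).
11. C. M. Dafermos, *The second law of thermodynamics and stability*, Arch. Ration. Mech. Anal. 70 (1979).
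12. T. C. Dorlas, *Orthogonality and completeness of the Bethe ansatz eigenstates of the nonlinear Schroedinger model*, Comm. Math. Phys. 154 (1993).
13. B. Doyon, J. Dubail, R. Konik, T. Yoshimura, *Large-scale description of interacting one-dimensional Bose gases: generalized hydrodynamics supersedes conventional hydrodynamics*, Phys. Rev. Lett. 119 (2017).
14. B. Doyon, F. Hübner, *Ab initio derivation of generalised hydrodynamics from a gas of interacting wave packets*, arXiv preprint (2023).
15. B. Doyon, T. Yoshimura, *A note on generalized hydrodynamics: inhomogeneous fields and other concepts*, SciPost Phys. 2 (2017).
16. D. Ferretti, *Locally uniform-in-time control for the effective dynamics of weakly interacting bosons in the iterated high-density thermodynamic limit*, arXiv:2612.11427.
17. D. Ferretti, K. Koskinen, *Effective dynamics for weakly interacting bosons in an iterated high-density thermodynamic limit*, arXiv preprint (2025).
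18. M. Gaudin, *Bose gas in one dimension. I. The closure property of the scattering wavefunctions*, J. Math. Phys. 12 (1971).
19. E. Gutkin, *Integrable systems with delta-potential*, Duke Math. J. 49 (1982).
20. G. J. Heckman, E. M. Opdam, *Yang's system of particles and Hecke algebras*, Ann. of Math. 145 (1997).
21. M. Lewin, *Geometric methods for nonlinear many-body quantum systems*, J. Funct. Anal. 260 (2011).
22. E. H. Lieb, W. Liniger, *Exact analysis of an interacting Bose gas. I*, Phys. Rev. 130 (1963).
23. E. H. Lieb, R. Seiringer, J. Yngvason, *One-dimensional behavior of dilute, trapped Bose gases*, Comm. Math. Phys. 244 (2004).
24. D. Lundholm, J. P. Solovej, *Local exclusion and Lieb–Thirring inequalities for intermediate and fractional statistics*, Ann. Henri Poincaré 15 (2014).
25. C. Menotti, S. Stringari, *Collective oscillations of a one-dimensional trapped Bose–Einstein gas*, Phys. Rev. A 66 (2002).
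26. B. Nachtergaele, H.-T. Yau, *Derivation of the Euler equations from quantum dynamics*, Comm. Math. Phys. 243 (2003).
27. S. Olla, S. R. S. Varadhan, H.-T. Yau, *Hydrodynamical limit for a Hamiltonian system with weak noise*, Comm. Math. Phys. 155 (1993).
28. B. Pozsgay, Y. Jiang, G. Takács, *$T\bar T$-deformation and long range spin chains*, J. High Energy Phys. (2020).
29. M. Schemmer, I. Bouchoule, B. Doyon, J. Dubail, *Generalized hydrodynamics on an atom chip*, Phys. Rev. Lett. 122 (2019).
30. C. N. Yang, C. P. Yang, *Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction*, J. Math. Phys. 10 (1969).
31. H.-T. Yau, *Relative entropy and hydrodynamics of Ginzburg–Landau models*, Lett. Math. Phys. 22 (1991).
32. T. Yoshimura, H. Spohn, *Collision rate ansatz for quantum integrable systems*, SciPost Phys. 9 (2020).
33. A. B. Zamolodchikov, *Expectation value of composite field $T\bar T$ in two-dimensional quantum field theory*, arXiv:hep-th/0401146.
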